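# Reflexive Banach Spaces of Density $\aleph_d$ Without Unconditional Basic Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $d$ we construct, in ZFC, a reflexive Banach space of density $\aleph_d$ which contains no unconditional basic sequence. It is known to be consistent, relative to large cardinals, that no such space has density $\aleph_\omega$.

## 1. Introduction

This paper is about the following two cardinals.

*Definition.* An infinite sequence $(x_l)$ of nonzero vectors is an *unconditional basic sequence* if there is a constant $C$ such that
$$\Big\|\sum\varepsilon_la_lx_l\Big\|\le C\Big\|\sum a_lx_l\Big\|$$
for all finitely supported $(a_l)$ and all signs $(\varepsilon_l)$. Let $\mathfrak{nc}$ be the least infinite cardinal such that every Banach space of at least that density contains such a sequence, and let $\mathfrak{nc}_{\rm rfl}$ be the corresponding cardinal for reflexive spaces. If there is no such cardinal, the value is $\infty$.

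*Remark.* Gowers and Maurey [8] constructed a separable reflexive space without unconditional basic sequences. Argyros and Tolias [3] found a non-reflexive example of density $2^{\aleph_0}$. Argyros, Lopez-Abad and Todorcevic [2] found a reflexive one of density $\aleph_1$.

In the other direction, Ketonen [10] bounded $\mathfrak{nc}$ by the first $\omega$-Erdős cardinal. Dodos, Lopez-Abad and Todorcevic [5] proved that $\mathfrak{nc}\le\aleph_\omega$ is consistent relative to large cardinals.

This leaves the problem of the densities $\aleph_2,\aleph_3,\dots$ (see [6] and [12]). The closest result is due to Lopez-Abad and Todorcevic [12]: for every finite $d$ there is a normalized weakly null sequence of length $\omega_d$ without unconditional *subsequences*. This does not exclude unconditional sequences in its span. To our knowledge, the existence of a reflexive example was open already for $\aleph_2$, and no example of density greater than the continuum was known in any model of set theory.

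We construct a reflexive example of density $\aleph_d$ for every finite $d$. Thus $\mathfrak{nc}\ge\mathfrak{nc}_{\rm rfl}\ge\aleph_\omega$, and by [5] this bound cannot be raised in ZFC, granted the consistency of the large cardinals used there.

The method comes from Schlumprecht's space [17], whose norm dominates the sums $\sum_{i\le\ell}\|E_ix\|/\log_2(\ell+1)$ over successive sets. In that space, $\ell_1$-averages of rapidly increasing lengths imitate the unit vectors, and this produces vectors which distinguish one weight from the others. We replace the successive sets by differences of subalgebras of an algebra on $\omega_d$. The weighted sums then serve a second purpose: they yield block sequences on which every subalgebra acts almost like an initial segment. On such sequences the separable estimates survive.

The result suggests two further questions, which we do not answer.

*Problem.* Suppose a cardinal carries an algebra with countably many operations and no infinite free set. Is it the density of a reflexive space without unconditional basic sequences? Is there, in ZFC, a space of density $(2^{\aleph_0})^+$ without unconditional basic sequences?

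## 2. Construction of $X$

Fix an integer $d\ge0$, and put $\kappa=\omega_d$ and $D=2^{d+2}$. Scalars are real, and an ordinal is identified with the set of its predecessors.

Let $c_{00}(\kappa)$ be the space of finitely supported functions on $\kappa$, with unit vectors $e_\alpha$. Its elements also act as functionals, by $\phi(x)=\sum_\alpha\phi(\alpha)x(\alpha)$. Restriction to $E\subset\kappa$ is denoted by $P_E$. For nonzero $x,y$ we write $x<y$ if $\max\operatorname{supp}x<\min\operatorname{supp}y$. A *block sequence* is a sequence $y_1<y_2<\cdots$ in $c_{00}(\kappa)$, and a *block* of it is a nonzero finite linear combination of its terms.

For each infinite $\gamma<\kappa$ fix a bijection $\theta_\gamma:\gamma\to|\gamma|$. Define $f,g:\kappa^2\to\kappa$ as follows.

- If $\gamma$ is infinite, $f(\gamma,\xi)=\theta_\gamma(\xi)$ for $\xi<\gamma$, and $g(\gamma,\xi)=\theta_\gamma^{-1}(\xi)$ for $\xi<|\gamma|$.
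- If $0<\gamma<\omega$, then $f(\gamma,\xi)=\gamma-1$.
- All remaining values $f(\gamma,\xi)$ and $g(\gamma,\xi)$ are equal to $\gamma$.

Call $B\subset\kappa$ *closed* if it is closed under $f$ and $g$. Every ordinal $\alpha\le\kappa$ is closed, and so is every intersection of closed sets. Put
$$\operatorname{cl}_0H=H,\qquad \operatorname{cl}_{p+1}H=\operatorname{cl}_pH\cup f\big((\operatorname{cl}_pH)^2\big)\cup g\big((\operatorname{cl}_pH)^2\big).$$
The closure of $H$ is $\operatorname{cl}H=\bigcup_p\operatorname{cl}_pH$. If $H$ is finite, so is each $\operatorname{cl}_pH$. If $H$ is countable, so is $\operatorname{cl}H$.

A finite family $(B_i,B_i')$ of pairs of closed sets is *sparse* if each point belongs to at most $D$ of the sets $B_i\triangle B_i'$.

The next lemma contains all the combinatorics we need. Part (b) goes back to Kuratowski [11]. Part (c) is the bounded alternation argument familiar from model theory [18]. Part (d) is the Erdős–Hajnal colouring of shift graphs [7].

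**Lemma 1.**

a) *There is no infinite strictly decreasing sequence of closed sets.*

b) *Among any $d+2$ distinct points of $\kappa$, one lies in the closure of the others.*

c) *There is a nondecreasing $R:\mathbb N\to\mathbb N$ such that every sequence of $R(r)$ closed sets has a subsequence $B_1,B_1',\dots,B_r,B_r'$ whose pairs form a sparse family.*

d) *There is a map $c:\kappa^{d+1}\to\omega$ such that $c(\beta_0,\dots,\beta_d)\ne c(\beta_1,\dots,\beta_{d+1})$ whenever $\beta_s\ne\beta_{s+1}$ for all $s\le d$.*

*Proof of Lemma 1.* a) Let $B_1\supset B_2\supset\cdots$ be closed. We show by induction on $i\le d$ that $B_s\cap\omega_i$ is eventually constant. For $i=0$ these sets are ordinals, so this is clear.

Suppose $B_s\cap\omega_i=E$ for $s\ge s_0$. For such $s$ and for $\gamma\in B_s\cap[\omega_i,\omega_{i+1})$ we have $B_s\cap\gamma=\theta_\gamma^{-1}(E)$. Hence $B_{s+1}\cap\omega_{i+1}$ is an initial segment of $B_s\cap\omega_{i+1}$. The order types stabilize, and therefore so do the sets.

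b) We show that every finite $F\subset\omega_i$ lies in the closure of at most $i+1$ of its points. For $i=0$ take the maximum. Now let $F\subset\omega_{i+1}$ and $\gamma=\max F\ge\omega_i$. By induction, $\theta_\gamma(F\setminus\{\gamma\})$ lies in the closure of at most $i+1$ points $\theta_\gamma(\xi)$ with $\xi\in F\setminus\{\gamma\}$. The closure of these $\xi$ together with $\gamma$ contains $F$.

c) For any $D$ closed sets, some pattern of membership in $\{0,1\}^D$ is realized by no point. Otherwise, index the sets as $B_G$ with $G\subset\{1,\dots,d+2\}$, and choose points $\beta_s$ such that $\beta_s\in B_G$ exactly when $s\in G$. These points contradict (b).

Colour each increasing $D$-tuple from the sequence by a pattern which it omits. By Ramsey's theorem a sufficiently long sequence has a homogeneous subsequence $B_1,B_1',\dots,B_r,B_r'$. If a point belonged to $D$ of the sets $B_i\triangle B_i'$, we could select one set from each of those pairs so that the point realizes the omitted pattern. So the family is sparse.

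d) For $d=0$ take the identity. For $d\ge1$ embed $\omega_d$ into $\{0,1\}^{\omega_{d-1}}$. For $\alpha\ne\beta$ let $\partial(\alpha,\beta)$ consist of the first coordinate where they differ and the digit of $\alpha$ there. We regard it as an element of $\omega_{d-1}$, and put $\partial(\alpha,\alpha)=0$. If $\alpha\ne\beta\ne\gamma$, then $\partial(\alpha,\beta)\ne\partial(\beta,\gamma)$. Apply the map already found for $d-1$ to $(\partial(\beta_0,\beta_1),\dots,\partial(\beta_{d-1},\beta_d))$. ∎

Fix $R$ and $c$ as in Lemma 1, and put
$$m_1=4D,\qquad m_{j+1}=m_j^2,\qquad n_0=1,\qquad n_j=m_j^6\,n_{j-1}^{m_j+1}\,R(n_{j-1})^2 .$$

A *history* is a finite, possibly empty, sequence $(\phi_k,U_k)_{k\le r}$. Here $U_1\subset\dots\subset U_r$ are finite subsets of $\kappa$, and $\phi_k$ is a rational valued element of $c_{00}(\kappa)$ supported in $U_k$.

Two histories of the same length are *isomorphic* if there is a bijection $\pi:U_r\to U_r'$ which carries each $U_k$ to $U_k'$ and each $\phi_k$ to $\phi'_k$, preserves the values of $c$, and preserves in both directions the relations $f(\alpha,\beta)=\gamma$ and $g(\alpha,\beta)=\gamma$. There are only countably many isomorphism classes, which we call *types*. Choose an injection $\sigma$ from the pairs $(j,\tau)$, with $j$ odd and $\tau$ a type, into the even positive integers, such that
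$$m_{\sigma(j,\tau)}\ge n_j^2 .$$

Let $K_0=\{0\}\cup\{\pm e_\alpha:\alpha<\kappa\}$. Let $K_1,K_2,\dots$ be the smallest subsets of $c_{00}(\kappa)$ which satisfy the following two rules, where $K=\bigcup_{j\ge0}K_j$.

(i) Let $j\ge2$ be even, let $r\le n_j$, let $(B_i,B_i')_{i\le r}$ be sparse, and let $\phi_1,\dots,\phi_r\in K$. Then
$$\frac1{m_j}\sum_{i\le r}(P_{B_i}-P_{B_i'})\phi_i\in K_j .$$

(ii) Let $j$ be odd, and let $(\phi_k,U_k)_{k\le n_j}$ be a history with $\phi_1<\dots<\phi_{n_j}$. Suppose that $\phi_k\in K_{\sigma(j,\tau_{k-1})}$ for each $k$, where $\tau_{k-1}$ is the type of the first $k-1$ terms. Then for every closed $B$,
$$\pm\frac1{m_j}P_B\sum_{k\le n_j}\phi_k\in K_j .$$

A history as in (ii) is called *$j$-special*. We define $X$ as the completion of $c_{00}(\kappa)$ under the norm
$$\|x\|=\sup_{\phi\in K}\phi(x).$$
For closed $A$, let $X_A$ be the closed span of $\{e_\alpha:\alpha\in A\}$.

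**Proposition 2.**

a) *Each $K_j$ is symmetric and invariant under $P_B$ for closed $B$, so $\|P_B\|\le1$. For $j\ge1$ and $\phi\in K_j$ we have $\|\phi\|_\infty\le D/m_j$. The family $(e_\alpha)_{\alpha<\kappa}$ is a normalized monotone transfinite basis of $X$.*

b) *If $j$ is even, $r\le n_j$ and $(B_i,B_i')_{i\le r}$ is sparse, then*
$$\sum_{i\le r}\|(P_{B_i}-P_{B_i'})x\|\le m_j\|x\|\qquad(x\in X).$$
*In particular, if $x_1<\dots<x_r$, then*
$$\Big\|\sum_{i\le r}x_i\Big\|\ge\frac1{m_j}\sum_{i\le r}\|x_i\|.\tag{1}$$

c) *For $j\ge1$ and $\phi\in K_j$ there is a sparse family of at most $n_j$ pairs such that*
$$|\phi(x)|\le\frac1{m_j}\sum_i\|(P_{B_i}-P_{B_i'})x\|\qquad(x\in X).$$

*Proof of Proposition 2.* Part (a) follows by induction on the construction. Coordinate projections commute, and $P_BP_{B'}=P_{B\cap B'}$. Each coordinate of a member of $K_j$ is $1/m_j$ times a signed sum of at most $D$ coordinates of earlier members of $K$. The assertion about the basis follows because ordinals are closed sets.

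For (b), apply rule (i) to functionals which almost norm the vectors $(P_{B_i}-P_{B_i'})x$. For (1), take $B_i'=\min\operatorname{supp}x_i$ and $B_i=\max\operatorname{supp}x_i+1$.

Part (c) is immediate for even $j$. For odd $j$, use the pairs of ordinals just described for the supports of the $\phi_k$, and the inequality $\|P_B\|\le1$. ∎

*Remark.* For $d=0$ the closed sets are the initial segments, and $X$ is a variant of the space in [8], with lacunary weights as in [1]. Rule (ii) uses the coding idea of Maurey and Rosenthal [13], in the form given to it in [8]. Codes which record only an isomorphism type occur in [2] and [12], and shift graphs also play a role in [12]. The new ingredients are rule (i), its consequence Lemma 4, and the comparison of isomorphic histories in Lemma 6.

**Theorem 3.** *The space $X$ is reflexive, has density $\aleph_d$, and contains no unconditional basic sequence.*

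*Remark.* The basis of $X$ is weakly null, so Theorem 3 contains the result of [12] quoted above. Under the continuum hypothesis, $d=2$ gives an example of density greater than $2^{\aleph_0}$.

The proof rests on three lemmas, which are proved in Section 3. They concern the following kind of sequence.

*Definition.* Let $A$ be a countable closed set. A normalized block sequence $(z_l)$ in $X_A$ is *$A$-fine* if there are finite sets $F_1\subset F_2\subset\cdots$ with union $A$ such that $\operatorname{supp}z_i\subset F_l$ for $i<l$, and
$$\|P_Bz_l\|\le2^{-l-D-3}\qquad\text{for every closed }B\not\supset F_l .$$

**Lemma 4.** *Let $A$ be a countable closed set, and let $(y_l)$ be a normalized block sequence in $X_A$.*

a) *If $P_B$ is strictly singular on the closed span of $(y_l)$ for every closed $B\subsetneq A$, then there is an $A$-fine sequence of blocks of $(y_l)$.*

b) *Suppose that $(P_By_l)$ is weakly null for every closed $B\subsetneq A$. Suppose also that $\|x^*\|\le1$ and $x^*(y_l)\ge\delta>0$ for all $l$. Then there is an $A$-fine sequence $(z_l)$ with $x^*(z_l)\ge\delta$ for all $l$.*

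Put $M=12D(D+5)$.

**Lemma 5.** *Let $(z_l)$ be $A$-fine.*

a) *The closed convex hull of $(z_l)$ contains $0$.*

b) *For every even $j$ and every tail of $(z_l)$, there are a block $x$ of that tail and a functional $\phi\in K_j$ such that*
$$\phi(x)=1,\qquad \|x\|\le M,\qquad \operatorname{supp}\phi\subset A\cap[\min\operatorname{supp}x,\max\operatorname{supp}x],$$
*and*
$$|\psi(x)|\le \frac{M}{m_{\min(i,j)}}\qquad(\psi\in K_i,\ i\ge1,\ i\ne j).$$

**Lemma 6.** *Let $(z_l)$ be $A$-fine and let $j\ge3$ be odd. Then $(z_l)$ has blocks $x_1<\dots<x_{n_j}$ such that*
$$\Big\|\sum_kx_k\Big\|\ge\frac{n_j}{m_j}\qquad\text{and}\qquad\Big\|\sum_k(-1)^kx_k\Big\|\le\frac{3Mn_j}{m_j^2}.$$

*Proof of Theorem 3.* The density is $\aleph_d$, because the $e_\alpha$ have dense span and are $1$-separated.

Consider either of the properties "contains an unconditional basic sequence" and "is not reflexive". If $X$ has it, then by Lemma 1(a) there is a minimal closed set $A$ such that $X_A$ has it. Both properties are witnessed by separable subspaces, so $A$ is countable. Both pass to hyperplanes, so $A$ has no largest element. For each $\alpha\in A$, the set $A\cap\alpha$ is a proper closed subset of $A$.

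<u>There is no unconditional basic sequence.</u> Take $A$ minimal for the first property.

Let $Y\subset X_A$ be any infinite dimensional subspace with an unconditional basis. Every infinite dimensional subspace of $Y$ contains an unconditional basic sequence. By minimality, $P_B$ is therefore strictly singular on $Y$ for every closed $B\subsetneq A$.

Applying this to the sets $A\cap\alpha$, we can choose successive normalized blocks of the basis of $Y$ which are arbitrarily small perturbations of a normalized block sequence $(y_l)$ in $X_A$. Then $(y_l)$ is unconditional, and the preceding paragraph applies to its closed span. Lemma 4(a) gives an $A$-fine sequence of blocks of $(y_l)$. By Lemma 6, the unconditional constant of $(y_l)$ is at least $m_j/(3M)$ for every odd $j\ge3$. This is impossible.

<u>Reflexivity.</u> Take $A$ minimal for the second property. Choose $\gamma_1<\gamma_2<\cdots$ cofinal in $A$. The projections $P_{\gamma_l}$ define a Schauder decomposition of $X_A$, and its summands are reflexive by minimality. The decomposition is boundedly complete, by Proposition 2(b) and because $n_j/m_j\to\infty$.

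A space with a shrinking and boundedly complete decomposition into reflexive spaces is reflexive [16]. So our decomposition is not shrinking. Hence there are a normalized block sequence $(y_l)$ in $X_A$, a functional $x^*$ of norm one, and $\delta>0$ such that $x^*(y_l)\ge\delta$ for all $l$.

If $B\subsetneq A$ is closed, then $(P_By_l)$ is bounded and coordinatewise null in the reflexive space $X_B$. It is therefore weakly null. Lemma 4(b) gives an $A$-fine sequence on which $x^*\ge\delta$, contrary to Lemma 5(a). ∎

## 3. Proof of Lemmas 4, 5 and 6

*Proof of Lemma 4.* Fix a nonempty finite $F\subset A$ and put
$$\mathcal B=\{B\subset A: B\text{ is closed and }F\not\subset B\}.$$
This is a compact subset of the metrizable space $\{0,1\}^A$. For finitely supported $v$, the function
$$h_v(B)=\|P_Bv\|$$
is continuous on $\mathcal B$.

It suffices to find, in any tail of $(y_l)$, a normalized block $z$ with $\|h_z\|_\infty$ as small as we please, and with $x^*(z)\ge\delta$ in case (b). Indeed, $P_Bz=P_{B\cap A}z$ for every closed $B$, so the sets $F_l$ and the vectors $z_l$ can then be chosen recursively.

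We begin with an estimate for independent random signs $\varepsilon_k$. If $v_1,\dots,v_N$ are finitely supported vectors of norm at most one, and $j$ is even, then
$$\mathbb E\Big\|\frac1N\sum_{k\le N}\varepsilon_kh_{v_k}\Big\|_\infty\le\frac{m_j}{n_j}+\frac{R(n_j)}{\sqrt N}.\tag{2}$$

To see this, consider on $\mathcal B$ the pseudometric
$$\rho(B,B')=\frac1N\sum_{k\le N}\|(P_B-P_{B'})v_k\| .$$
By Proposition 2(b), a sparse family of $n_j$ pairs satisfies $\sum_i\rho(B_i,B_i')\le m_j$. By Lemma 1(c), among any $R(n_j)$ members of $\mathcal B$ there are thus two at distance at most $m_j/n_j$. So $\mathcal B$ has an $(m_j/n_j)$-net with fewer than $R(n_j)$ points.

Replacing $B$ by a nearest point of the net changes $N^{-1}\sum\varepsilon_kh_{v_k}(B)$ by at most $m_j/n_j$. At each point of the net, the expected absolute value of this sum is at most $N^{-1/2}$. This proves (2).

**Claim 1.** *Let $\mathcal Y$ be a set of finitely supported vectors in the unit ball of $X_A$. Suppose that $0$ lies in the pointwise closure of $\mathcal H=\{h_v:v\in\mathcal Y\}$. Then $\mathcal H$ has convex combinations of arbitrarily small supremum norm.*

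Letting first $N$ and then $j$ tend to infinity in (2), we see that no sequence in $\mathcal H$ is equivalent to the unit vector basis of $\ell_1$. By Rosenthal's theorem [14], every sequence in $\mathcal H$ has a pointwise convergent subsequence.

We now use the following theorem of Rosenthal [15] and of Bourgain, Fremlin and Talagrand [4]. Let $\mathcal H$ be a uniformly bounded set of continuous functions on a compact metric space, and suppose that every sequence in $\mathcal H$ has a pointwise convergent subsequence. Then every function in the pointwise closure of $\mathcal H$ is the pointwise limit of a sequence in $\mathcal H$.

So some sequence in $\mathcal H$ converges pointwise to $0$. It is weakly null in $C(\mathcal B)$, and Mazur's theorem gives the claim.

<u>Part (b).</u> Let $\mathcal Y$ be the convex hull of a tail of $(y_l)$. For $B_1,\dots,B_r\in\mathcal B$, the sequence $(P_{B_1}y_l,\dots,P_{B_r}y_l)$ is weakly null in $X^r$. By Mazur's theorem, $\mathcal Y$ satisfies the hypothesis of Claim 1.

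Since $h_v$ is convex in $v$, we obtain $w\in\mathcal Y$ with $\|h_w\|_\infty$ arbitrarily small. We have $\delta\le x^*(w)\le\|w\|\le1$, so $z=w/\|w\|$ is as required.

<u>Part (a).</u> For $B_1,\dots,B_r\in\mathcal B$, the operator $v\mapsto(P_{B_1}v,\dots,P_{B_r}v)$ is strictly singular on the closed span of $(y_l)$. Hence Claim 1 applies to the set of normalized blocks of any tail.

Let $j$ be even and put $N=n_{j+2}$. Apply Claim 1 to $N$ successive tails, and read the convex coefficients as probabilities. This gives independent random normalized blocks $v_1,\dots,v_N$ of the prescribed tail, each taking finitely many values, such that always $v_1<\dots<v_N$, and
$$\|\mathbb Eh_{v_k}\|_\infty\le m_j^{-5}\qquad(k\le N).$$

We use the usual symmetrization inequality for independent random vectors,
$$\mathbb E\Big\|\sum_k(h_{v_k}-\mathbb Eh_{v_k})\Big\|_\infty\le2\,\mathbb E\Big\|\sum_k\varepsilon_kh_{v_k}\Big\|_\infty .$$
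Together with (2) and the choice of the $n_j$, it yields
$$\mathbb E\Big\|\frac1N\sum_kh_{v_k}\Big\|_\infty\le m_j^{-5}+2\Big(\frac{m_j}{n_j}+\frac{R(n_j)}{\sqrt{n_{j+2}}}\Big)\le5m_j^{-5}.$$

For some outcome, therefore, $w=N^{-1}\sum v_k$ satisfies $\|h_w\|_\infty\le5m_j^{-5}$. On the other hand, (1) gives $\|w\|\ge1/m_{j+2}=m_j^{-4}$. Thus $z=w/\|w\|$ satisfies $\|h_z\|_\infty\le5/m_j$, and $j$ may be taken as large as we wish. ∎

*Proof of Lemma 5.* Throughout, "block" means a block of $(z_l)$. If $x=\sum a_lz_l$, then $|a_l|\le2\|x\|$, because projections onto intervals of ordinals have norm at most $2$. Summing the inequalities in the definition of a fine sequence, we obtain
$$\|P_Bx\|\le2^{-l_0-D-1}\|x\|\quad\text{if }x\in\operatorname{span}\{z_l:l\ge l_0\}\text{ and }B\not\supset F_{l_0}\text{ is closed}.\tag{3}$$

For blocks $x_1<\dots<x_N$ and an interval $I\subset\{1,\dots,N\}$, we write $x_I=\sum_{k\in I}x_k$. Our first claim reduces sparse families to families of intervals.

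**Claim 2.** *Let $x_1<\dots<x_N$ be blocks of norm at most $C$. Let $I$ be an interval, $i\ge1$, and $\phi\in K_i$. There are at most $n_i$ intervals $J_s\subset I$, possibly empty, such that each $k$ belongs to at most $D$ of them, and*
$$|\phi(x_I)|\le\frac1{m_i}\sum_s\big(\|x_{J_s}\|+5C\big).$$

For closed $B$, let $k(B)$ be the first $k$ with $\operatorname{supp}x_k\not\subset B$, or $N+1$ if there is none. The first $z_l$ occurring in $x_k$ has $l\ge k$, and the corresponding set $F_l$ contains the supports of $x_1,\dots,x_{k-1}$. So (3) gives
$$\|P_Bx_k\|\le2^{-k-D-1}\|x_k\|\qquad(k>k(B)).\tag{4}$$
Consequently $P_Bx_I$ is within $2C$ of $x_{I\cap[1,k(B))}$.

Take the sparse family $(B_s,B_s')$ given by Proposition 2(c), and order each pair so that $k(B_s')\le k(B_s)$. Put
$$J_s=\{k\in I:k(B_s')<k<k(B_s)\}.$$
Then $(P_{B_s}-P_{B_s'})x_I$ is within $5C$ of $x_{J_s}$, which gives the inequality.

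Suppose that some $k$ belongs to $J_s$ for all $s$ in a set $S$ of size $D+1$. Each point of $\operatorname{supp}x_k$ lies in every $B_s$ with $s\in S$. By sparseness it also lies in at least one $B_s'$ with $s\in S$. Hence
$$\prod_{s\in S}(1-P_{B_s'})\,x_k=0 .$$
Expanding the product, and using (4) and the contractivity of the projections, we get $\|x_k\|\le2^{D+1}2^{-D-2}\|x_k\|$. This contradiction proves Claim 2.

The next two claims are our version of the estimates for rapidly increasing sequences in [17] and [8].

**Claim 3.** *Let $x_1<\dots<x_N$ be blocks of norm at most $C$. Let $j\ge2$, $a\ge0$ and $b\ge C$. Suppose that*
$$|\phi(x_I)|\le a|I|+b$$
*for every interval $I$ and every $\phi\in K_i$ with $i\ge j$. Then, for every interval $I$,*
$$\|x_I\|\le\Big(a+\frac C{m_j^2}\Big)|I|+\frac{b\,n_j}{m_j^2n_{j-1}}.$$

We prove by induction on $p\ge0$ that, for all $I$,
$$\|x_I\|\le(a+2^{-p}C)|I|+b\,n_{j-1}^p .$$
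For $p=0$ this is the triangle inequality. In the inductive step, functionals in $K_0$ give at most $C\le b$, and functionals in $K_i$ with $i\ge j$ are covered by the hypothesis. If $1\le i<j$ and $\phi\in K_i$, then Claim 2 and $m_i\ge4D$ give
$$|\phi(x_I)|\le\frac{D(a+2^{-p}C)|I|+n_{j-1}(b\,n_{j-1}^p+5C)}{m_i}\le(a+2^{-p-1}C)|I|+b\,n_{j-1}^{p+1}.$$
Taking $p=m_j$ proves Claim 3.

Call a block $x$ *$(C,j)$-flat* if $\|x\|\le C$ and $|\phi(x)|\le C/m_i$ for all $\phi\in K_i$ with $1\le i<j$. Claim 2 shows that
$$\text{an average of $n_j$ successive blocks of norm at most $C_0$ is $((D+5)C_0,j)$-flat.}\tag{5}$$
Call blocks $x_1<\dots<x_N$ *$C$-rapidly increasing* if there are $j_1<\dots<j_{N+1}$ such that, for each $k$, the block $x_k$ is $(C,j_k)$-flat and $m_{j_{k+1}}\ge2^kD\|x_k\|_{\ell_1}$.

**Claim 4.** *Let $j\ge2$ and $C\ge1$, and let $x_1<\dots<x_{n_j}$ be $C$-rapidly increasing. Put $x=\frac{m_j}{n_j}\sum_kx_k$. Then $\|x\|\le3C$, and*
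$$|\psi(x)|\le\frac{3DC}{m_{\min(i,j)}}\qquad(\psi\in K_i,\ i\ge1,\ i\ne j).$$

Let $\psi\in K_i$ with $i\ge1$. If $j_k>i$, then $|\psi(x_k)|\le C/m_i$. If $j_{k+1}\le i$, then $|\psi(x_k)|\le2^{-k}$ by Proposition 2(a). At most one $k$ remains. Hence
$$|\psi(x_I)|\le\frac C{m_i}|I|+2C.\tag{6}$$
Claim 3, with $a=C/m_j$ and $b=2C$, now gives
$$\|x_I\|\le\frac{2C}{m_j}|I|+\frac{2Cn_j}{m_j^2n_{j-1}}.\tag{7}$$
In particular, $\|x\|\le3C$.

For $i>j$, inequality (6) gives
$$|\psi(x)|\le \frac{Cm_j}{m_i}+\frac{2Cm_j}{n_j}\le\frac{3C}{m_j}.$$
For $i<j$, Claim 2 and (7) give
$$|\psi(x)|\le\frac C{m_i}\Big(2D+\frac2{m_j}+\frac{5m_jn_{j-1}}{n_j}\Big)\le\frac{3DC}{m_i}.$$
This proves Claim 4.

<u>Part (a).</u> By (5) we can choose recursively a $(D+5)$-rapidly increasing sequence of length $n_j$ consisting of averages of the $z_l$. Its own average is a convex combination of the $z_l$. By Claim 4 this average has norm at most $3(D+5)/m_j$, and $j$ is arbitrary.

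<u>Part (b).</u> We first use James's blocking argument [9]. For each $N\ge2$, every tail contains blocks $u_1<\dots<u_N$ with
$$\|u_k\|\le2\qquad\text{and}\qquad\Big\|\frac1N\sum_ku_k\Big\|\ge1 .$$
Otherwise, by induction on $p$, every sum of $N^p$ consecutive vectors $z_l$ of that tail would have norm at most $(N/2)^p$. Choose an even $i$ with $n_{i-1}\ge N$, and take $p=m_i$. Then $N^p\le n_i$, so (1) bounds such a sum from below by $N^p/m_i>(N/2)^p$, a contradiction.

By (5), the given tail therefore contains a $C$-rapidly increasing sequence $x_1<\dots<x_{n_j}$ with $C=2(D+5)$ and $\|x_k\|\ge1$. Choose $\phi_k\in K$ with $\phi_k(x_k)\ge1/2$. After applying $P_A$, we may assume that $\phi_k$ is supported in $A$.

Let $E_k$ be the smallest interval of ordinals containing $\operatorname{supp}x_k$. By rule (i),
$$\phi=\frac1{m_j}\sum_kP_{E_k}\phi_k\in K_j .$$
The vector $x$ of Claim 4 satisfies $\phi(x)\ge1/2$. Since $6DC=M$, the pair $x/\phi(x)$, $\phi$ has all the required properties. ∎

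*Proof of Lemma 6.* We choose recursively a $j$-special history $(\phi_k,U_k)_{k\le n_j}$, with $U_k\subset A$, and blocks $x_k$. Put $U_0=\emptyset$.

Suppose the first $k-1$ terms have been chosen and have type $\tau_{k-1}$. Put $j_k=\sigma(j,\tau_{k-1})$. Let $x_k$ and $\phi_k\in K_{j_k}$ be given by Lemma 5(b). By (3), we may take $x_k$ in a tail so far out that $x_k$ follows the earlier blocks and
$$\|P_Ex_k\|\le 1/n_j\qquad\text{for every closed }E\not\supset U_{k-1}.\tag{8}$$
Since $\operatorname{supp}x_k$ and $U_{k-1}$ are finite, there is an integer $p_k$ such that
$$H\subset\operatorname{supp}x_k\ \text{ and }\ U_{k-1}\subset\operatorname{cl}H\quad\Longrightarrow\quad U_{k-1}\subset\operatorname{cl}_{p_k}H.\tag{9}$$
Set
$$U_k=U_{k-1}\cup\operatorname{cl}_{p_k}(\operatorname{supp}\phi_k).$$
This is a finite subset of $A$, and the recursion continues.

The functional $m_j^{-1}\sum\phi_k$ belongs to $K_j$ and takes the value $n_j/m_j$ at $\sum x_k$. This is the first inequality of the lemma.

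For the second, put $w_I=\sum_{k\in I}(-1)^kx_k$. We shall prove that
$$|\psi(w_I)|\le\frac M{m_j^2}|I|+M\tag{10}$$
for every interval $I$ and every $\psi\in K_i$ with $i\ge j$. Claim 3, with $a=M/m_j^2$ and $b=C=M$, then gives the required bound $3Mn_j/m_j^2$.

**Case 1: $i>j$.** The $j_k$ are distinct and greater than $j$. For all but at most one $k$, Lemma 5(b) gives $|\psi(x_k)|\le M/m_{j+1}=M/m_j^2$. The remaining term is at most $M$, so (10) holds.

**Case 2: $i=j$.** Write $\psi=\pm m_j^{-1}P_B\sum_k\psi_k$, where $B$ is closed and $(\psi_k,V_k)$ is a $j$-special history. Let $j_k'$ be its coded indices, so that $\psi_k\in K_{j_k'}$.

If $j'_{k'}\ne j_k$, then
$$|(P_B\psi_{k'})(x_k)|\le M/n_j^2$$
by Lemma 5(b) and the choice of $\sigma$. All such pairs $(k',k)$ together contribute at most $M$ to $m_j|\psi(w_I)|$.

Since $\sigma$ is injective, $j'_{k'}=j_k$ is possible only when $k'=k$. Let $r$ be the largest index with $j_r'=j_r$; it exists because $j_1'=j_1$. The pair $(r,r)$ contributes at most $M$. The first $r-1$ terms of the two histories are isomorphic, by a bijection $\pi:U_{r-1}\to V_{r-1}$. It remains to estimate the numbers
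$$a_k=(P_B\psi_k)(x_k)\qquad(k<r).$$
They satisfy $|a_k|\le M$. Call $k<r$ *active* if $|a_k|>1/n_j$.

We first show that
$$U_{k-1}\subset B\quad\text{and}\quad U_{k-1}\subset\pi(U_k)\qquad\text{for every active }k.\tag{11}$$
Put $H=B\cap\operatorname{supp}\psi_k\cap\operatorname{supp}x_k$. Then
$$|a_k|=|(P_B\psi_k)(P_{\operatorname{cl}H}x_k)|\le\|P_{\operatorname{cl}H}x_k\|.$$
By (8), we have $U_{k-1}\subset\operatorname{cl}H\subset B$. By (9), we also have $U_{k-1}\subset\operatorname{cl}_{p_k}H$.

Since $\pi$ carries $\phi_k$ to $\psi_k$, the set $G=\pi^{-1}(H)$ lies in $\operatorname{supp}\phi_k$. Hence $\operatorname{cl}_{p_k}G\subset U_k$. As $\pi$ preserves the graphs of $f$ and $g$ on $U_{r-1}$, induction on $p\le p_k$ gives $\pi(\operatorname{cl}_pG)=\operatorname{cl}_pH$. This proves (11).

Suppose now that there are at least $d+1$ active indices, and let $k_0<\dots<k_d$ be the largest $d+1$ of them. Let $\beta_0\in U_{k_0-1}$. By (11) we can choose successively $\beta_{s+1}\in U_{k_s}$, for $s=0,\dots,d$, with
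$$\pi(\beta_{s+1})=\beta_s .$$
Since $\pi$ preserves $c$,
$$c(\beta_0,\dots,\beta_d)=c(\beta_1,\dots,\beta_{d+1}).$$
By Lemma 1(d), $\beta_s=\beta_{s+1}$ for some $s$. Applying $\pi$ repeatedly gives $\beta_0=\beta_1$, and so $\pi(\beta_0)=\beta_0$.

Thus $\pi$ is the identity on $U_{k_0-1}$, and this set is contained in $B$ by (11). It follows that $P_B\psi_k=\phi_k$, and hence $a_k=1$, for every $k<k_0$. If there are fewer than $d+1$ active indices, put $k_0=1$.

In either situation, the indices below $k_0$ contribute at most $1$ to the alternating sum over an interval. Among the indices from $k_0$ to $r-1$, the active ones contribute at most $(d+1)M$, and the others at most $1$. Adding all contributions, we obtain
$$|\psi(w_I)|\le\frac{M+M+1+(d+1)M+1}{m_j}\le\frac{(d+5)M}{m_j}\le M .$$
This proves (10), and with it the lemma. ∎
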